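\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}

\begin{document}
\title{\bf Endpoint Maximal Estimates for Dispersive Equations on the Line:
Sobolev and $\alpha$-Modulation Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract.} Let $P$ be a dispersive symbol of order $a>0$, $a\neq1$, on the line.
First, we show that $f\mapsto\sup_{|t|\le1}|e^{itP(D)}f|$ is bounded from
$H^{a/4}(\R)$ to $L^2(\R)$. This is the endpoint of the global maximal estimates for
the Schr\"odinger equation ($H^{1/2}$) and the Airy equation ($H^{3/4}$). Next, we
settle the critical case of Carleson's problem for concave phases: if $0<a<1$,
almost everywhere convergence holds on $H^s(\R)$ if and only if $s\ge a/4$. The same
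endpoint is obtained for radial data in every dimension. Finally, we determine the
$\alpha$-modulation spaces $M^{s,\alpha}_{2,q}$, $1\le q\le\infty$, on which the
maximal estimate holds.

\vspace{0.2cm}{\bf Key words.} Maximal estimate, Pointwise convergence,
Concave phase, $\alpha$-modulation space, Wave packet.

\vspace{0.2cm}{\bf AMS subject classifications.} 42B25, 42B35, 42B37, 35Q41

\section{Introduction and definition}

A dispersive flow selects its own decomposition of the frequency space. If the symbol
has order $a$, then for times of size one its phase is essentially linear on intervals
of length $|\xi|^{1-a/2}$. For $0<a<2$ these intervals form an $\alpha$-covering in the
sense of Gr\"obner \cite{Gb}, with $\alpha=1-a/2$, which lies between the uniform
and the dyadic decompositions. Han and Wang \cite{HW} obtained sharp scaling and
embedding theorems for $\alpha$-modulation spaces by counting the members of one
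covering that meet a given member of another. We make a similar count in space-time, for
the tubes dual to the frequency intervals of two different dyadic shells, and solve an
endpoint problem for maximal functions.

Let $a>0$, $a\neq1$. Throughout, $P:\R\to\R$ is continuous, and for large $|\xi|$ it
is smooth and satisfies
\begin{equation}\label{symbol}
|P'(\xi)|\sim|\xi|^{a-1},\qquad |P''(\xi)|\sim|\xi|^{a-2},\qquad
|P^{(k)}(\xi)|\lesssim_k|\xi|^{a-k}\quad(k\ge3).
\end{equation}
Examples are $|\xi|^a$, $\xi^3$, $\xi|\xi|$ and the water wave symbol
$(\xi\tanh\xi)^{1/2}$. Put
$$
U(t)=\mathscr F^{-1}e^{itP}\mathscr F,\qquad U^*f(x)=\sup_{|t|\le1}|U(t)f(x)|.
$$
One asks for which $s$ the following statements hold for all $f\in H^s(\R)$:
\begin{gather}
\lim_{t\to0}U(t)f(x)=f(x)\quad\mbox{for a.e. }x,\label{conv}\\
\|U^*f\|_{L^2(\R)}\lesssim\|f\|_{H^s}.\label{glob}
\end{gather}

For $P=\xi^2$, Carleson \cite{Ca} and Dahlberg and Kenig \cite{DK} showed that
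\eqref{conv} holds exactly for $s\ge1/4$, and Sj\"olin \cite{Sj87} extended this to
$|\xi|^a$, $a>1$. The global estimate \eqref{glob} for $a>1$ holds if $s>a/4$ and
fails if $s<a/4$; see Kenig, Ponce and Vega \cite{KPV}, who used it to solve the KdV
equation, and Sj\"olin \cite{Sj94}. Rogers and Villarroya \cite{RV} found the sharp
$H^s(\R)\to L^r(\R)$ bounds for the Schr\"odinger maximal function when $r\ne2$,
leaving the case $(s,r)=(1/2,2)$. For $0<a<1$, Walther \cite{Wa} proved \eqref{conv}
for $s>a/4$ and showed that the corresponding maximal estimate fails for $s<a/4$.
The later results on concave phases in \cite{CS,De,JK} also omit the endpoint.
Endpoint convergence for the Schr\"odinger equation in dimensions $n\ge2$ has recently
been announced in \cite{OA}; that work concerns the local problem, and we do not use it.

As far as we know, the case $s=a/4$ has remained open in \eqref{glob} for every
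$a\ne1$, and in \eqref{conv} for every $0<a<1$. We prove that both hold:
\begin{equation}\label{main}
\|U^*f\|_{L^2(\R)}\lesssim\|f\|_{H^{a/4}(\R)} .
\end{equation}
For one dyadic shell, \eqref{main} is classical. The difficulty is to sum the shells
in $\ell^2$ instead of $\ell^1$. We show that a shell can nearly attain its bound only
where the graph of the maximizing time runs along tubes of that shell. Tubes of
different shells have different slopes, and a count of their crossings shows that the
shells are large on essentially disjoint sets.

We now fix the notation. We write $A\lesssim B$ if $A\le CB$ with a harmless
constant $C$, and $A\sim B$ if also $B\lesssim A$. Put
$\langle x\rangle=(1+|x|^2)^{1/2}$ and $x_+=\max(x,0)$. For a set $I\subset\R$ let
$\square_I=\mathscr F^{-1}1_I\mathscr F$. Given $0\le\alpha\le1$ and $j\ge1$, divide
each half of $\{2^j\le|\xi|<2^{j+1}\}$ into $\lceil2^{j(1-\alpha)}\rceil$ equal
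intervals, and let $\mathcal I^\alpha_j$ be the family so obtained. Let
$\mathcal I_0^\alpha=\{(-2,2)\}$. For $1\le q\le\infty$ we set
\begin{equation}\label{norm}
\|f\|_{M^{s,\alpha}_{2,q}}=\Big(\sum_{j\ge0}\sum_{I\in\mathcal I^\alpha_j}
2^{jsq}\|\square_If\|_2^q\Big)^{1/q},
\end{equation}
with a supremum if $q=\infty$. By Plancherel's identity this is equivalent to the
norm in \cite{Gb,HW}. In particular $M^{s,\alpha}_{2,2}=H^s$, $M^{s,0}_{2,q}$ is a
modulation space, and $M^{s,1}_{2,q}=B^s_{2,q}$.

Section 2 collects the known estimates that we use. In Section 3 we prove a bilinear
estimate and refine the bound for one shell. Section 4 contains the counting argument
and the proof of \eqref{main}. In Section 5 we treat $\alpha$-modulation spaces. The
examples showing that our conditions are necessary are given in Section 6.

\section{Some basic estimates}

In this section and the next, $\phi$ is a smooth real function on $[-1/2,3/2]$ with
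\begin{equation}\label{phase}
|\phi''|\sim1,\qquad|\phi^{(k)}|\lesssim_k1\quad(k\ge1).
\end{equation}
Our constants depend on $\phi$ only through these bounds. We write $z=(x,t)$ and
$$
Ef(x,t)=\int e^{i(x\xi+t\phi(\xi))}f(\xi)\,d\xi .
$$
A positive measure $\nu$ on $\R^2$ is called {\it admissible} if $\nu(B(z,r))\le r$
for all $z\in\R^2$ and $r\ge1$. The first estimate is the standard one behind
\cite{KPV,Sj94,Wa}.

\begin{prop}[{\bf Linear estimate}]\label{linear}
Let $\nu$ be admissible, ${\rm supp}\,f\subset[-1/4,5/4]$, $t_0\in\R$ and $R\ge1$. Then
$$
\int_{|t-t_0|\le R}|Ef|^2d\nu\lesssim R^{1/2}\|f\|_2^2 .
$$
\end{prop}

\begin{proof}
Let $\chi\in C_c^\infty(-1/2,3/2)$ be real and equal to $1$ on $[-1/4,5/4]$. By a
$TT^*$ argument it suffices to bound the operator with kernel $E(\chi^2)(z-z')$ on
$L^2(\nu)$ over the strip. Van der Corput's lemma and integration by parts give
$|E(\chi^2)(z)|\lesssim\langle z\rangle^{-1/2}$, and
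$|E(\chi^2)(z)|\lesssim\langle z\rangle^{-2}$ if $|x|\ge C|t|$. Schur's test gives the
bound $R^{1/2}$.
\end{proof}

If $F$ is bounded and $\widehat F$ is supported in a disc of radius $O(\rho)$,
$\rho\le1$, then for $p\ge1$, $k\ge3$ and admissible $\nu$,
\begin{equation}\label{const}
|F|^p\lesssim|F|^p*\omega_\rho,\qquad \omega_\rho*\nu\lesssim\rho,
\qquad\mbox{where }\omega_\rho(z)=\rho^2\langle\rho z\rangle^{-k}.
\end{equation}
The change of variables $(\xi,\eta)\mapsto(\xi+\eta,\phi(\xi)+\phi(\eta))$ and
Plancherel's identity give the classical estimate
\begin{equation}\label{bilL2}
\|Ef_1Ef_2\|_{L^2(\R^2)}\lesssim\|f_1\|_2\|f_2\|_2
\qquad\mbox{if }\ {\rm dist}({\rm supp}f_1,{\rm supp}f_2)\gtrsim1 .
\end{equation}

\subsection{Wave packets}

Let $R$ be large. Fix a real $\psi\in C_c^\infty(-1,1)$ with
$\sum_{k\in\mathbb Z}\psi(\cdot-k)^2=1/2\pi$. For
$T=(\xi_T,x_T)\in R^{-1/2}\mathbb Z\times R^{1/2}\mathbb Z$ put
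$$
\psi_T(\xi)=R^{1/4}\psi\big(R^{1/2}(\xi-\xi_T)\big)e^{-ix_T\xi}.
$$
These functions form a tight frame. Thus, with $c_T=\langle f,\psi_T\rangle$ and for
any set $\mathbb W$ of indices,
\begin{equation}\label{frame}
f=\sum_Tc_T\psi_T,\qquad\sum_T|c_T|^2=\|f\|_2^2,\qquad
\Big\|\sum_{T\in\mathbb W}c_T\psi_T\Big\|_2^2\le\sum_{T\in\mathbb W}|c_T|^2 .
\end{equation}
Only indices with ${\rm dist}(\xi_T,{\rm supp}f)\le R^{-1/2}$ occur. For
$|t|\lesssim R$, integration by parts gives
\begin{equation}\label{decay}
|E\psi_T(x,t)|\lesssim_kR^{-1/4}
\big\langle R^{-1/2}(x-x_T+t\phi'(\xi_T))\big\rangle^{-k}.
\end{equation}
Fix a small $\varepsilon>0$ and divide $[-R,R]^2$ into equal squares $Q$ of side
$\sim R^{1/2}$. Let $\T(Q)$ be the set of those $T$ for which
$|x-x_T+t\phi'(\xi_T)|\le R^{1/2+\varepsilon}$ at the centre $(x,t)$ of $Q$.

The next result is the case $p=6$, in the plane, of a theorem of Guth, Iosevich, Ou
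and Wang. Note that $E\psi_T$ has $L^6$ norm $O(1)$ on $\{|t|\lesssim R\}$.

\begin{prop}[{\bf \cite[Theorem 4.2]{GIOW}, Refined decoupling}]\label{dec}
Let $\mathbb W$ be a set of indices with $\xi_T\in[-1/4,5/4]$, and let $\mathcal Y$ be
a family of squares such that $\#(\mathbb W\cap\T(Q))\le M$ for all
$Q\in\mathcal Y$, where $M\ge1$. Then
$$
\int_{\bigcup_{Q\in\mathcal Y}3Q}\Big|\sum_{T\in\mathbb W}c_TE\psi_T\Big|^6dz
\lesssim_\varepsilon R^{C\varepsilon}M^2\sum_{T\in\mathbb W}|c_T|^6 .
$$
\end{prop}

\subsection{Incidences}

We also need the planar two-ends Furstenberg inequality of Wang and Wu, which rests on
the work of Ren and Wang \cite{RW}. We state it for the centres of the $\delta$-discs
that form a shading of density $\sim k\delta$, and with the weaker factor
$\delta^{\varepsilon_1}$ in place of $\delta^{\varepsilon+\varepsilon_1/2}$.

\begin{prop}[{\bf \cite[Theorem 2.1]{WW}, Two-ends inequality}]\label{furst}
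Let $0<\varepsilon_2<\varepsilon_1<1$ and $0<\delta<1$. Let $\mathcal L$ be a set of
lines in $\R^2$ with $\delta$-separated directions. For each $l\in\mathcal L$ let
$Z(l)$ be a $\delta$-separated set of $k\ge1$ points, lying in a fixed disc and within
$O(\delta)$ of $l$. Suppose that each disc of radius $\delta^{\varepsilon_1}$ contains
$O(\delta^{\varepsilon_2}k)$ points of $Z(l)$. Then
$$
\#\bigcup_{l\in\mathcal L}Z(l)\gtrsim_{\varepsilon_1,\varepsilon_2}
\delta^{\varepsilon_1}(k\delta)^{1/2}\,k\,\#\mathcal L .
$$
\end{prop}

\section{Refined estimate on a dyadic shell}

\subsection{Bilinear estimate}

Proposition \ref{linear} is attained by one wave packet. Wu \cite{Wu} showed that the
broad part of $Ef$ obeys a better weighted $L^2$ bound, by combining refined decoupling
with the two-ends inequality. We need a bilinear variant, because it can be summed over
all angular scales without a factor $R^\varepsilon$. Steps 4 and 5 below follow his
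approach. Any gain in the exponent will do, and we fix
$$
\gamma=1/1000 .
$$

\begin{prop}\label{bilinear}
Let $f_1,f_2$ be supported in $[0,1]$, with supports at distance at least $1/4$. Then
for admissible $\nu$ and $R\ge1$,
\begin{equation}\label{bil}
\int_{|t|\le R}|Ef_1Ef_2|\,d\nu\lesssim R^{1/2-\gamma}\|f_1\|_2\|f_2\|_2 .
\end{equation}
\end{prop}

\begin{proof}
By Proposition \ref{linear} we may take $R$ large.

\smallskip
\noindent{\bf Step 1.} {\it Reductions.} Expand $f_i$ as in \eqref{frame}, with
coefficients $c_{i,T}$, and put
$$
m_{i,k}^2=\sum_T|c_{i,T}|^2\langle 2k-x_T/R\rangle^{-2},\qquad k\in\mathbb Z .
$$
Then $\sum_km_{1,k}m_{2,k}\lesssim\|f_1\|_2\|f_2\|_2$. On the square
$(2kR,0)+[-R,R]^2$, the packets with $|x_T-2kR|\ge CR$ contribute
$O(R^{-10}m_{i,k})$ to $Ef_i$, by \eqref{decay}. The coefficients of the other $O(R)$
packets have $\ell^2$ norm $O(m_{i,k})$. After a translation and a normalization, it
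is therefore enough to bound the integral over $[-R,R]^2$ by $CR^{1/2-\gamma}$ when
$$
f_i=\sum_{T\in\T_i}c_{i,T}\psi_T,\qquad\sum_{T\in\T_i}|c_{i,T}|^2\le1,
\qquad|x_T|\lesssim R .
$$
The supports of these functions are still at distance at least $1/5$.

We discard the coefficients smaller than $R^{-10}$ and sort the others into
$O(\log R)$ dyadic classes. At the cost of a factor $(\log R)^2$ we may then assume
\begin{equation}\label{flat}
|c_{i,T}|^2\lesssim1/\#\T_i .
\end{equation}
We restrict $\nu$ to $[-R,R]^2$, so that it has mass $O(R)$. On a square $Q$ the
packets outside $\T(Q)$ contribute $O(R^{-10})$. Errors of this size are omitted below.

\smallskip
\noindent{\bf Step 2.} {\it Leading intervals.} Put $\rho=R^{-1/200}$ and
$A=\lceil\rho^{-1/4}\rceil$. Divide the frequency axis into intervals $\tau$ of length
$\rho$, and set
$$
F_{i,\tau}=\sum_{T\in\T_i,\ \xi_T\in\tau}c_{i,T}E\psi_T,\qquad
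M_{i,\tau}(Q)=\#\{T\in\T_i\cap\T(Q):\xi_T\in\tau\}.
$$
For each pair $(i,Q)$ choose $A$ intervals with the largest values of $M_{i,\tau}(Q)$,
and call them {\it leading}. Let $G_i=(\sum_\tau|F_{i,\tau}|^2)^{1/2}$. On $Q$, the sum
of $|F_{1,\tau}F_{2,\tau'}|$ over the pairs of leading intervals is at most $AG_1G_2$.
Each $F_{1,\tau}F_{2,\tau'}$ has Fourier support in a disc of radius $O(\rho)$. Hence
\eqref{const}, \eqref{bilL2} and \eqref{frame} give
$\int G_1^2G_2^2\,d\nu\lesssim\rho$, and
\begin{equation}\label{lead}
A\int G_1G_2\,d\nu\lesssim A(\rho R)^{1/2}\lesssim R^{1/2-1/800}.
\end{equation}

In the remaining terms one of the two intervals is not leading, by symmetry the first.
Fix $\tau$, $\tau'$ and a dyadic number $1\le M\lesssim R$. Let $Y$ be the union of
the squares $Q$ such that $\tau$ is not leading for $(1,Q)$ and
$M\le M_{1,\tau}(Q)<2M$. We claim that
\begin{equation}\label{claim}
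\mathcal J:=\int_Y|F_{1,\tau}F_{2,\tau'}|\,d\nu\lesssim\rho^{-1}R^{15/32+C\varepsilon}.
\end{equation}
There are $O(\rho^{-2}\log R)$ choices of $(\tau,\tau',M)$, and $15/32+3/200<0.49$.
So \eqref{lead} and \eqref{claim} imply \eqref{bil} when $\varepsilon$ is small.

\smallskip
\noindent{\bf Step 3.} {\it A bound for small $M$.} Let
$e_i(Q)=\sum_{T\in\T_i\cap\T(Q)}|c_{i,T}|^2$. If $T_1\in\T_1$ and $T_2\in\T_2$, then
$|\phi'(\xi_{T_1})-\phi'(\xi_{T_2})|\gtrsim1$, so both belong to $\T(Q)$ for only
$O(R^{2\varepsilon})$ squares. Therefore
$\sum_Qe_1(Q)e_2(Q)\lesssim R^{2\varepsilon}$. For $Q\subset Y$ we have
$$
\sup_Q|F_{1,\tau}|^2\lesssim MR^{-1/2}e_1(Q),\qquad
\int_Q|F_{2,\tau'}|^2d\nu\lesssim R^{1/4}e_2(Q).
$$
The first bound follows from \eqref{decay} and the Cauchy--Schwarz inequality, and the
second from Proposition \ref{linear} at scale $R^{1/2}$. It follows that
\begin{equation}\label{smallM}
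\mathcal J\lesssim M^{1/2}R^{-1/8}\sum_Q\big(\nu(Q)e_1(Q)e_2(Q)\big)^{1/2}
\lesssim M^{1/2}R^{3/8+\varepsilon}.
\end{equation}

\smallskip
\noindent{\bf Step 4.} {\it Counting the packets.} We show that
\begin{equation}\label{count}
\#\T_1\gtrsim\rho\,R^{-3/4-C\varepsilon}M^{3/2}\nu(Y).
\end{equation}
We may assume $\nu(Y)>0$. Put $\delta=R^{-1/2+\varepsilon}$ and
$\mu(S)=R^{-1}\nu(Y\cap RS)$. The measure $\mu$ has mass $m=\nu(Y)/R$, and
$\mu(B(z,r))\le r$ for $r\ge\delta$. Choose a constant $0<\lambda_0\le1$ with
$\lambda_0|\phi'|\le1/2$, and let $\pi_\lambda(x,t)=t+\lambda x$. Then
$$
\int_0^{\lambda_0}(\mu\times\mu)\{|\pi_\lambda(z-z')|\le\delta\}\,d\lambda
\lesssim\iint\min\Big(1,\frac{\delta}{|z-z'|}\Big)d\mu\,d\mu\lesssim m\delta\log R .
$$
Fix $\lambda$ for which the integrand on the left is $O(m\delta\log R)$. By the
Cauchy--Schwarz inequality, $\pi_\lambda(R^{-1}Y)$ meets $\gtrsim m/(\delta\log R)$
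intervals of the grid $\delta\mathbb Z$. So there is a finite set $D\subset R^{-1}Y$ on
which the values of $\pi_\lambda$ are $10\delta$-separated, with
\begin{equation}\label{Dsize}
\#D\gtrsim R^{-1/2-2\varepsilon}\nu(Y).
\end{equation}

We pass to the dual plane. To $z=(x,t)\in D$ and $T\in\T_1$ we assign the line and
the point
$$
l_z=\{(v,y):y=x+\pi_\lambda(z)v\},\qquad
p_T=\frac{(\phi'(\xi_T),\ x_T/R)}{1-\lambda\phi'(\xi_T)} .
$$
The lines $l_z$ have $\delta$-separated directions, and the points $p_T$ lie in a fixed
disc. If $Rz\in Q$ and $T\in\T(Q)$, then $|x-x_T/R+t\phi'(\xi_T)|\lesssim\delta$.
Substituting $t=\pi_\lambda(z)-\lambda x$, we see that $p_T$ is within $O(\delta)$ of
$l_z$. The map $(\xi_T,x_T/R)\mapsto p_T$ is bi-Lipschitz. Hence a disc of radius
$\delta$ contains $O(R^{2\varepsilon})$ points $p_T$, and the points $p_T$ in a disc of
radius $\rho$ come from $O(1)$ of our frequency intervals.

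Let $z\in D$ and $Rz\in Q\subset Y$. Since $\tau$ is not leading, each of the $A$
leading intervals contains $\xi_T$ for at least $M$ indices $T\in\T_1\cap\T(Q)$. Take
$\lceil A/2\rceil$ pairwise non-adjacent leading intervals. From each of them select
$M'=\lceil cR^{-2\varepsilon}M\rceil$ such indices with $\delta$-separated $p_T$,
where $c>0$ is small. The selected points form a $\delta$-separated set $Z(l_z)$ of
$k=\lceil A/2\rceil M'$ points. A disc of radius $\rho$ contains
$O(M')=O(\rho^{1/4}k)$ of them. Proposition \ref{furst}, with
$\delta^{\varepsilon_1}=\rho$ and $\varepsilon_2=\varepsilon_1/4$, gives
$$
\#\T_1\gtrsim\rho\,\delta^{1/2}k^{3/2}\,\#D .
$$
Together with \eqref{Dsize} this proves \eqref{count}.

\smallskip
\noindent{\bf Step 5.} {\it A bound for large $M$.} We use \eqref{const} at unit
scale, Proposition \ref{dec} and \eqref{flat} to obtain
$$
\int_Y|F_{1,\tau}|^6d\nu\lesssim R^{C\varepsilon}M^2(\#\T_1)^{-2}.
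$$
By H\"older's inequality and \eqref{count},
$$
\int_Y|F_{1,\tau}|^2d\nu\lesssim R^{C\varepsilon}
\Big(\frac{M\nu(Y)}{\#\T_1}\Big)^{2/3}
\lesssim\rho^{-2/3}M^{-1/3}R^{1/2+C\varepsilon}.
$$
Applying Proposition \ref{linear} to $F_{2,\tau'}$, we get
\begin{equation}\label{largeM}
\mathcal J\lesssim\rho^{-1/3}M^{-1/6}R^{1/2+C\varepsilon}.
\end{equation}
The geometric mean of \eqref{smallM} and \eqref{largeM}, with weights $1/4$ and $3/4$,
yields \eqref{claim}.
\end{proof}

\subsection{Concentration on tubes}

We can now show that the linear estimate on a graph improves unless the graph runs
along a tube. It is essential for Section 4 that no factor $R^\varepsilon$ appears.

\begin{prop}\label{refined}
Let $R$ be large and $\kappa\ge R^{-1}$. Let $X\subset\R$ and $t:X\to[-R,R]$ be
measurable. Suppose that
\begin{equation}\label{thin}
\big|\{x\in X:|x-y+t(x)\phi'(\xi)|\le R^{1/2}\}\big|\le\kappa R
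\end{equation}
for all $y\in\R$ and $\xi\in[-1/2,3/2]$. Then for $f$ supported in $[0,1]$,
$$
\int_X|Ef(x,t(x))|^2dx\lesssim\kappa^\gamma R^{1/2}\|f\|_2^2 .
$$
\end{prop}

\begin{proof}
Let $\nu$ be the image of Lebesgue measure on $X$ under $x\mapsto(x,t(x))$. The
$\nu$-measure of a set is at most the length of its projection on the $x$-axis. In
particular $\nu/2$ is admissible, and by Proposition \ref{linear} we may assume
$\kappa\le1$.

Let $r_0$ be the dyadic number with $r_0\le(\kappa R)^{-1/2}<2r_0$. For dyadic
intervals $\tau,\tau'\subset[0,1]$ of equal length, write $\tau\approx\tau'$ if they are
neither equal nor adjacent, but have adjacent parents. Put $f_\tau=f1_\tau$. The Whitney
decomposition, as in \cite{TVV}, gives
\begin{equation}\label{whitney}
|Ef|^2\le\sum_{r_0\le r\le1/4}\ \sum_{\tau\approx\tau',\,|\tau|=r}|Ef_\tau Ef_{\tau'}|
+3\sum_{|\tau|=r_0}|Ef_\tau|^2 ,
\end{equation}
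where $r$ runs over dyadic numbers.

\smallskip
\noindent{\bf Step 1.} {\it The first sum.} A pair $\tau\approx\tau'$ of length $r$ lies
in an interval $[\xi_0,\xi_0+h]\subset[0,1]$ with $h=4r$. The phase
$$
\tilde\phi(\eta)=h^{-2}\big(\phi(\xi_0+h\eta)-\phi(\xi_0)-h\eta\phi'(\xi_0)\big)
$$
satisfies \eqref{phase} uniformly. Let $\tilde E$ be the associated operator, and put
$g_\tau(\eta)=f_\tau(\xi_0+h\eta)$. Then
$$
|Ef_\tau|=h\,|\tilde Eg_\tau|\circ\Lambda,\qquad
\Lambda(x,t)=\big(h(x+t\phi'(\xi_0)),\,h^2t\big),
$$
and $\|g_\tau\|_2=h^{-1/2}\|f_\tau\|_2$. The same holds for $\tau'$. The preimage under
$\Lambda$ of a disc of radius $u$ projects onto an interval of length $O(uh^{-2})$ on
the $x$-axis. So $ch^2\Lambda_*\nu$ is admissible, and it is supported in
$|t|\le Rh^2$, where $Rh^2\ge1$. Proposition \ref{bilinear} gives
$$
\int|Ef_\tau Ef_{\tau'}|\,d\nu\lesssim
h^{-1}(Rh^2)^{1/2-\gamma}\|f_\tau\|_2\|f_{\tau'}\|_2 .
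$$
Each $\tau$ has $O(1)$ partners. The first sum in \eqref{whitney} therefore contributes
at most
$$
CR^{1/2}\sum_{r\ge r_0}(Rr^2)^{-\gamma}\|f\|_2^2\lesssim\kappa^\gamma R^{1/2}\|f\|_2^2 .
$$

\noindent{\bf Step 2.} {\it The second sum.} Let $\theta\subset[0,1]$ be an interval of
length at most $R^{-1/2}$. Only $O(1)$ values of $\xi_T$ occur in the expansion
\eqref{frame} of $f_\theta$. By \eqref{decay},
$$
|Ef_\theta(x,t)|^2\lesssim R^{-1/2}\sum_T|c_T|^2
\big\langle R^{-1/2}(x-x_T+t\phi'(\xi_T))\big\rangle^{-2},\qquad |t|\le R .
$$
Hence \eqref{thin} implies
$\int|Ef_\theta|^2d\nu\lesssim\kappa R^{1/2}\|f_\theta\|_2^2$. An interval of length
$r_0$ is a disjoint union of $O(\kappa^{-1/2})$ such intervals $\theta$. By the
Cauchy--Schwarz inequality, the second sum contributes
$O(\kappa^{1/2}R^{1/2}\|f\|_2^2)$.
\end{proof}

\section{Endpoint maximal estimate}

Proposition \ref{linear} and the triangle inequality give the maximal estimate on the
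Besov space $B^{a/4}_{2,1}$. To reach $H^{a/4}$ we compare the shells with each other.
In \cite{HW} two coverings are compared through the number of pieces of one that meet
a piece of the other. Here we count the tubes of a lower shell that meet one tube of a
higher shell.

\begin{thm}\label{endpoint}
Let $a>0$, $a\ne1$, and let $P$ satisfy \eqref{symbol}. Then
$$
\Big\|\sup_{|t|\le1}|U(t)f|\Big\|_{L^2(\R)}\lesssim\|f\|_{H^{a/4}(\R)} .
$$
\end{thm}

We prove this when $\widehat f$ has compact support. By density, $U(t)f(x)$ then has,
for every $f\in H^{a/4}$, a representative which is continuous in $t\in[-1,1]$ for
almost every $x$ and satisfies the estimate. We always use this representative. In
particular \eqref{conv} holds on $H^{a/4}$.

\begin{proof}
For $F\in C^1[-1,1]$ one has
$\sup|F|^2\lesssim\int_{-1}^1(|F|^2+|F||F'|)\,dt$. Apply this to
$F(t)=e^{-itP(\xi_0)}U(t)\square_If(x)$, where $I$ is a bounded interval and
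$\xi_0\in I$. Plancherel's identity gives
\begin{equation}\label{sob}
\|U^*\square_If\|_2^2\lesssim\Big(1+\sup_{\xi\in I}|P(\xi)-P(\xi_0)|\Big)
\|\square_If\|_2^2 .
\end{equation}
This handles any fixed bounded set of frequencies. Negative frequencies are reduced to
positive ones by reflection.

Let $X$ be a bounded interval and let $t:X\to[-1,1]$ be measurable. Put
$$
f_j=\square_{[2^j,2^{j+1})}f,\qquad u_j(x)=|U(t(x))f_j(x)|,\qquad
d_j=2^{ja/4}\|f_j\|_2 .
$$
Let $j_0$ be a large integer depending on $P$. It suffices to prove that
\begin{equation}\label{goal}
\Big\|\sum_ju_j\Big\|_{L^2(X)}\lesssim\Big(\sum_jd_j^2\Big)^{1/2}
\end{equation}
uniformly in $X$ and $t(\cdot)$, where the indices are at least $j_0$ and belong to one
residue class modulo $j_0$. All indices below are of this kind.

\smallskip
\noindent{\bf Step 1.} {\it Tubes.} Put
$$
\ell_j=2^{j(a-1)},\qquad\kappa_j=2^{-ja/4}.
$$
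Choose $C_0$ so that $C_0^{-1}\ell_j\le|P'|\le C_0\ell_j$ on $[2^{j-1},2^{j+2}]$ for
all large $j$. A {\it $j$-tube} is a set
$$
\Theta=\{(x,t):|t|\le1,\ |x-y+vt|\le\kappa_j^2\ell_j\},\qquad
y\in\R,\quad C_0^{-1}\ell_j\le|v|\le C_0\ell_j .
$$
Its width $\kappa_j^2\ell_j=2^{-j(1-a/2)}$ is dual to the covering with
$\alpha=1-a/2$, and its projection on the $x$-axis has length $O(\ell_j)$. Let
$$
S(\Theta)=\{x\in X:(x,t(x))\in\Theta\}.
$$

Take $R=2^{ja}$, $\phi(\eta)=2^{-ja}P(2^j(1+\eta))$ and
$g(\eta)=\widehat{f_j}(2^j(1+\eta))$. Then \eqref{phase} holds uniformly in $j$, and
$$
|U(t)f_j(x)|=c\,2^j|Eg(2^jx,Rt)|,\qquad\|g\|_2\sim2^{-j/2}\|f_j\|_2 .
$$
Proposition \ref{linear} gives
\begin{equation}\label{one}
\|u_j\|_{L^2(X)}\lesssim d_j .
\end{equation}
For measurable $X'\subset X$ and $\kappa\ge2^{-ja}$, Proposition \ref{refined} gives
\begin{equation}\label{gain}
|X'\cap S(\Theta)|\le\kappa\ell_j\ \mbox{ for all $j$-tubes }\Theta
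\quad\Longrightarrow\quad\|u_j\|_{L^2(X')}\lesssim\kappa^{\gamma/2}d_j .
\end{equation}

\smallskip
\noindent{\bf Step 2.} {\it Selection.} For each $j$ we select $j$-tubes
$\Theta_1,\Theta_2,\dots$ successively, for as long as possible, subject to
$$
\Big|S(\Theta_k)\setminus\bigcup_{k'<k}S(\Theta_{k'})\Big|\ge\kappa_j\ell_j .
$$
The process stops because $|X|<\infty$. Let $X_j=\bigcup_kS(\Theta_k)$. Every $j$-tube
$\Theta$ satisfies $|S(\Theta)\setminus X_j|<\kappa_j\ell_j$, so by \eqref{gain},
\begin{equation}\label{off}
\|u_j\|_{L^2(X\setminus X_j)}\lesssim\kappa_j^{\gamma/2}d_j .
\end{equation}
The sets added at the successive stages are disjoint, and each lies in the projection
of its tube. Hence, for every interval $I$,
\begin{equation}\label{number}
\#\{\mbox{selected $j$-tubes whose projection meets }I\}
\lesssim\frac{|I|+\ell_j}{\kappa_j\ell_j}.
\end{equation}

\smallskip
\noindent{\bf Step 3.} {\it Counting the crossings.} Let $i<j$. Consider a $j$-tube
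$\Theta$ and an $i$-tube $\Theta'$, with parameters $(y,v)$ and $(y',v')$. Since
$a\neq1$ and $j-i\ge j_0$, one of $|v|$, $|v'|$ is at least twice the other. Therefore
$$
|1/v-1/v'|\gtrsim1/\min(\ell_i,\ell_j).
$$
On $\Theta\cap\Theta'$ we have $|t+(x-y)/v|\lesssim\kappa_j^2\le\kappa_i^2$ and
$|t+(x-y')/v'|\lesssim\kappa_i^2$. Eliminating $t$, we find that $x$ lies in an
interval of length $O(\kappa_i^2\min(\ell_i,\ell_j))$. This bounds
$|S(\Theta)\cap S(\Theta')|$. We sum over the selected $i$-tubes and use
\eqref{number}:
$$
|X_i\cap S(\Theta)|\lesssim
\frac{\ell_i+\ell_j}{\kappa_i\ell_i}\,\kappa_i^2\min(\ell_i,\ell_j)
\lesssim\kappa_i\ell_j .
$$
This holds for every $j$-tube $\Theta$, whether $a>1$ or $a<1$. By \eqref{gain},
\begin{equation}\label{cross}
\|u_j\|_{L^2(X_i)}\lesssim\kappa_i^{\gamma/2}d_j,\qquad i<j .
\end{equation}

\smallskip
\noindent{\bf Step 4.} {\it Summation.} We split $X_j$ according to the last earlier
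set that contains a given point:
$$
X_j^*=X_j\setminus\bigcup_{i<j}X_i,\qquad
X_j^i=(X_j\cap X_i)\setminus\bigcup_{i<k<j}X_k\quad(i<j).
$$
Then
$$
\sum_ju_j=\sum_ju_j1_{X\setminus X_j}+\sum_ju_j1_{X_j^*}
+\sum_i\sum_{j>i}u_j1_{X_j^i}.
$$
The sets $X_j^*$ are pairwise disjoint. For fixed $i$, the sets $X_j^i$ are pairwise
disjoint subsets of $X_i$. So \eqref{off}, \eqref{one} and \eqref{cross} give
$$
\Big\|\sum_ju_j\Big\|_{L^2(X)}\lesssim\sum_j\kappa_j^{\gamma/2}d_j
+\Big(\sum_jd_j^2\Big)^{1/2}
+\sum_i\kappa_i^{\gamma/2}\Big(\sum_{j>i}d_j^2\Big)^{1/2}.
$$
Since $\sum_i\kappa_i^{\gamma/2}<\infty$, this proves \eqref{goal}.
\end{proof}

For radial data and concave phases, convergence was known for $s>a/4$; see \cite{De}
and the references there. The usual reduction through Bessel functions, as in
\cite{Sj95}, now gives the endpoint.

\begin{cor}\label{radial}
Let $n\ge2$. For radial $f\in H^{a/4}(\R^n)$,
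$$
\Big\|\sup_{|t|\le1}|e^{itP(|D|)}f|\Big\|_{L^2(\R^n)}\lesssim\|f\|_{H^{a/4}(\R^n)},
$$
and $e^{itP(|D|)}f\to f$ almost everywhere as $t\to0$.
\end{cor}

\begin{proof}
By density we may assume that $\widehat f$ has compact support. Put $r=|x|$ and
$g(\sigma)=\sigma^{(n-1)/2}\widehat f(\sigma e_1)$ for $\sigma>0$. Then
$$
r^{(n-1)/2}e^{itP(|D|)}f(x)=c_n\int_0^\infty(r\sigma)^{1/2}J_{n/2-1}(r\sigma)
e^{itP(\sigma)}g(\sigma)\,d\sigma .
$$
We have $u^{1/2}J_{n/2-1}(u)=\beta e^{iu}+\bar\beta e^{-iu}+O(\min(1,u^{-1}))$ for a
constant $\beta$. Theorem \ref{endpoint} applies to the first two terms. The operator
with kernel $\min(1,(r\sigma)^{-1})$ is bounded on $L^2(0,\infty)$, by Schur's test
with the function $\sigma^{-1/2}$.
\end{proof}

\section{Maximal estimate on $\alpha$-modulation spaces}

The critical index is determined by the number of intervals of $\mathcal I_j^\alpha$
needed to carry an extremal example. Up to constants this number is $2^{jb}$, where
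$$
b=\min\big\{a/2,\ (1-a/2-\alpha)_+\big\}.
$$
Denote
$$
s_c=\begin{cases}
\frac a4-b\big(\frac1q-\frac12\big),&1\le q\le2,\\[1mm]
\frac a4+(1-\alpha)\big(\frac12-\frac1q\big),&2<q\le\infty .
\end{cases}
$$

\begin{thm}\label{modul}
Let $0\le\alpha\le1$ and $1\le q\le\infty$. Then
\begin{equation}\label{modest}
\|U^*f\|_{L^2(\R)}\lesssim\|f\|_{M^{s,\alpha}_{2,q}}
\end{equation}
holds if and only if either $q\le2$ and $s\ge s_c$, or $q>2$ and $s>s_c$.
\end{thm}

\begin{thm}\label{carleson}
Let $0<a<1$, $0\le\alpha\le1$, $1\le q\le2$ and $s\ge0$. Then \eqref{conv} holds for
all $f\in M^{s,\alpha}_{2,q}$ if and only if $s\ge s_c$. In particular, it holds for
all $f\in H^s(\R)$ if and only if $s\ge a/4$.
\end{thm}

\begin{proof}[Proof of Theorems \ref{modul} and \ref{carleson}] ({\bf Sufficiency})

\noindent{\bf Case 1.} $q=1$. For $I\in\mathcal I^\alpha_j$, Theorem \ref{endpoint}
and \eqref{sob} give
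$$
\|U^*\square_If\|_2\lesssim\min\big\{2^{ja/4},\,2^{j(a-1+\alpha)_+/2}\big\}
\|\square_If\|_2=2^{j(a/4-b/2)}\|\square_If\|_2 .
$$
Summing over $I$ and $j$, we obtain \eqref{modest} with $s=s_c$.

\noindent{\bf Case 2.} $1<q\le2$. The case $q=2$ is Theorem \ref{endpoint}. For any
measurable $t(x)\in[-1,1]$ the operator $f\mapsto U(t(x))f(x)$ is linear, and $s_c$ is
an affine function of $1/q$. So \eqref{modest} follows by complex interpolation
\cite{HW}, which by \eqref{norm} is here just the interpolation of weighted
$\ell^q(L^2)$ spaces.

\noindent{\bf Case 3.} $q>2$. Since $\#\mathcal I_j^\alpha\sim2^{j(1-\alpha)}$,
H\"older's inequality gives the embedding $M^{s,\alpha}_{2,q}\subset H^{a/4}$ for
$s>s_c$, as in \cite{HW}. Theorem \ref{endpoint} applies.

For $q\le2$, the functions with compact Fourier support are dense in
$M^{s,\alpha}_{2,q}$. Hence \eqref{modest} implies \eqref{conv}.
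\end{proof}

\section{Sharpness for the maximal estimate and the convergence}

The examples below are built from the wave packet of Dahlberg and Kenig \cite{DK}. Their
norms are found by counting intervals, and in the last example we separate the packets
by translations, as in \cite{HW}. By H\"older's inequality, if $\widehat f$ is supported
in $\{|\xi|\sim N\}$ and its support meets at most $K$ intervals of the
$\alpha$-covering, then
\begin{equation}\label{tiles}
\|f\|_{M^{s,\alpha}_{2,q}}\lesssim N^sK^{1/q-1/2}\|f\|_2,\qquad1\le q\le2 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{carleson}] ({\bf Necessity})
Let $0<a<1$ and $s<s_c$.

\smallskip
\noindent{\bf Step 1.} {\it One frequency.} Fix a nonzero Schwartz function $\chi$ with
${\rm supp}\,\widehat\chi\subset[-1,1]$, and a small $\varepsilon\in(0,a)$. For large
$N$ put
$$
t_N=N^{-\varepsilon},\qquad d=\frac{4\pi}{t_N|P'(N)|},\qquad
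m=\lfloor c(t_NN^a)^{1/2}\rfloor,
$$
where $c>0$ is small, and let
$$
g_N(x)=\frac{\chi(x)}m\sum_{k=0}^{m-1}e^{i(N+kd)x}.
$$
We have $d\gg1$ and $md\sim N^{1-a/2+\varepsilon/2}\ll N$. Thus
$\|g_N\|_2\sim m^{-1/2}$, and the support of $\widehat{g_N}$ meets
$O(\min\{m,1+mdN^{-\alpha}\})=O(N^{b+\varepsilon})$ intervals of the covering. By
\eqref{tiles},
\begin{equation}\label{smallnorm}
\|g_N\|_{M^{s,\alpha}_{2,q}}\lesssim N^{s-s_c+\varepsilon}\to0,
\end{equation}
provided that $\varepsilon<s_c-s$.

Since $|P'(\xi)|\lesssim N^{a-1}$ for $\xi\sim N$, we have, uniformly in $x$ and
$|t|\le1$,
$$
U(t)g_N(x)=\frac{\chi(x)}m\sum_{k=0}^{m-1}e^{i(N+kd)x+itP(N+kd)}+O(N^{a-1}).
$$
In particular $|U(t)g_N|\le C$. For $0<t\le t_N$, Taylor's formula gives
$$
tP(N+kd)=tP(N)+ktdP'(N)+O(c^2).
$$
For every $x$ there is $t\in[t_N/2,t_N]$ with $d(x+tP'(N))\in2\pi\mathbb Z$. At this
time the phases of all $m$ terms agree up to $O(c^2)$ modulo $2\pi$. Since
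$U(t)g_N(x)$ is continuous in $t$ uniformly in $x$, there is a finite set
$\mathcal T_N\subset\mathbb Q\cap[t_N/2,t_N]$ such that
\begin{equation}\label{big}
\max_{t\in\mathcal T_N}|U(t)g_N(x)|\ge\tfrac12|\chi(x)|-CN^{a-1},\qquad x\in\R .
\end{equation}

\noindent{\bf Step 2.} {\it Divergence.} Let also $s\ge0$, so that
$M^{s,\alpha}_{2,q}\subset L^2$. By \eqref{smallnorm} we can choose $N_k\to\infty$ with
$$
\|k!\,g_{N_k}\|_{M^{s,\alpha}_{2,q}}\le
2^{-k}\Big(1+\sum_{l<k}\#\mathcal T_{N_l}\Big)^{-1}.
$$
Then $f=\sum_{k\ge1}k!\,g_{N_k}$ belongs to $M^{s,\alpha}_{2,q}$. The tail
$r_k=\sum_{l>k}l!\,g_{N_l}$ satisfies
$$
\Big\|\max_{t\in\mathcal T_{N_k}}|U(t)r_k|\Big\|_2
\le\#\mathcal T_{N_k}\|r_k\|_2\lesssim2^{-k},
$$
so these maxima tend to zero almost everywhere. The terms with $l<k$ contribute
$O((k-1)!)$ to $U(t)f$. By \eqref{big}, for almost every $x$,
$$
\max_{t\in\mathcal T_{N_k}}|U(t)f(x)|\ge k!\,\big(\tfrac12|\chi(x)|-o(1)\big).
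$$
The function $\chi$ is analytic, so it is nonzero almost everywhere. Thus $U(t)f(x)$ is
unbounded as $t\to0$ through the rationals, for almost every $x$. Only countably many
times are involved, so \eqref{conv} fails for any choice of representatives.
\end{proof}

\begin{proof}[Proof of Theorem \ref{modul}] ({\bf Necessity})
Let $N=2^j$ be large, and let $I\subset[N,2N]$ be an interval with left endpoint $\eta$
and length $\sim cN^{1-a/2}$, where $c$ is small. Put $h_I=\mathscr F^{-1}1_I$. By
Taylor's formula, $|U(t)h_I(x)|\gtrsim|I|$ when $x=-tP'(\eta)$ and $|t|\le1$. Hence
\begin{equation}\label{packet}
\|U^*h_I\|_{L^2(|x|\le|P'(\eta)|)}\gtrsim N^{(a-1)/2}|I|\sim N^{a/4}\|h_I\|_2 .
\end{equation}

\noindent{\bf Case 1.} $q\le2$ and $a<1$. If $s<s_c$, then \eqref{smallnorm} and
\eqref{big} contradict \eqref{modest}.

\noindent{\bf Case 2.} $q\le2$ and $a>1$. Here $b=(1-a/2-\alpha)_+$, and $I$ meets
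$O(N^b)$ intervals of the covering. So \eqref{modest}, \eqref{tiles} and
\eqref{packet} force $s\ge s_c$.

\noindent{\bf Case 3.} $q>2$. It suffices to exclude $s=s_c$. Let $J$ be large. For
$J\le j<2J$, divide $[2^j,2^{j+1})$ into equal intervals $I$ as above, and put
$$
f=\sum_{J\le j<2J}2^{-j(a/4+1/2)}\sum_{I\subset[2^j,2^{j+1})}h_I(\cdot-y_I).
$$
The modulus $|\widehat f|$ is constant on each $[2^j,2^{j+1})$ and does not depend on
the points $y_I$. By \eqref{norm}, $\|f\|_{M^{s_c,\alpha}_{2,q}}\sim J^{1/q}$. There
are finitely many packets, and each $U^*h_I$ belongs to $L^2$. If the $y_I$ are far
enough apart, \eqref{packet} therefore gives
$$
\|U^*f\|_2^2\gtrsim\sum_{J\le j<2J}2^{-j}\sum_{I\subset[2^j,2^{j+1})}\|h_I\|_2^2\sim J .
$$
This contradicts \eqref{modest} as $J\to\infty$.
\end{proof}

\end{document}
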